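# Kähler metrics of positive scalar curvature on uniruled threefolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a projective threefold is uniruled if and only if it is birational to a projective manifold with a Kähler metric of positive scalar curvature. The metrics come from an existence theorem which holds in all dimensions. It applies to every manifold obtained from a possibly singular Fano fibration by a chain of $K$-negative birational morphisms.

## Table of Contents

1. Introduction
2. Preliminaries
3. The scalar curvature equation with a source
4. Levels of small mass and exceptional divisors
5. Small fibers
6. Fano towers and uniruled threefolds

Appendix A. A uniform estimate

## 1. Introduction

The link between positive scalar curvature and rational curves goes back to Yau [22]. He showed that the plurigenera of a compact Kähler manifold of positive total scalar curvature vanish, and that for surfaces the converse holds up to birational equivalence. Hitchin [14] constructed such metrics on many rational surfaces, and proved that in dimension at least three positive scalar curvature survives the blow-up of a point. LeBrun [17] settled the Riemannian question for Kähler surfaces by Seiberg-Witten theory, and Brown [4] completed the Kähler classification of surfaces. In any dimension, Heier and Wong [12] deduced from [3] that a projective manifold of positive total scalar curvature is uniruled. This leaves the converse problem:

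*Is every uniruled projective manifold birational to one which carries a Kähler metric of positive scalar curvature?*

As far as we know, the problem has been open in every dimension from three on. In this paper we solve it in dimension three.

**Main result (Theorem 6.4).** *A smooth projective threefold $X$ is uniruled if and only if there is a birational morphism $Y\to X$ such that $Y$ is a projective manifold with a Hodge metric of positive scalar curvature.*

The natural approach is to start from a Mori fiber space birational to $X$ and to make its fibers small. This works for a projective bundle, and it works for a smooth Fano manifold by the Calabi-Yau theorem [23]. A general Mori fiber space, however, has singular fibers and a singular total space. A gluing construction would need model metrics near all these fibers and on resolutions of all terminal singularities, and such models are not available. We use no model metrics. Instead we prove one global inequality for Kähler potentials.

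**A Source Term**

Rather than asking for constant scalar curvature, we prescribe the measure $S(\omega_\varphi)\,\omega_\varphi^n$. The prescribed measure is not invariant under automorphisms, and consequently the linearized equation is always invertible. The equation can be solved when the entropy plus the Ricci term of the K-energy dominates a multiple of the entropy. This is the continuity method of Chen and Cheng [7] with a different lower order term. We claim no novelty for the criterion, which may well have been noticed before, and we include its proof for completeness.

**Levels of Small Mass**

Coercivity is often proved by comparing the negative part of $c_1$ with Tian's $\alpha$-invariant [21], see e.g. [8]. On a resolution the negative part is much too large for that. Our main device is to cut a potential at a level below which only a small fraction of its Monge-Ampère mass lies. Below the cut, the $\alpha$-invariant is effectively large. We see this through an auxiliary Monge-Ampère equation, in the manner of [7] and [11]. Above the cut, an exceptional divisor contributes in proportion to its volume, which can be made small. Thus a $K$-negative birational morphism costs an arbitrarily small part of the entropy, whatever the singularities are.

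**Small Fibers**

The same cut controls the negative curvature of the base of a Fano fibration. Here we also need exponential integrability along the fibers. Uniform estimates of this kind are known for certain flat families [9]. We derive what we need for an arbitrary morphism from the incidence correspondence that defines the Chow form.

**Higher Dimensions**

The analysis is valid in all dimensions (Theorem 6.2). It gives positive scalar curvature on every smooth Mori fiber space, and it solves the problem for all varieties birational to conic bundles. Dimension three enters only through J. A. Chen's resolution of terminal singularities by divisorial contractions [5]. We do not know such a resolution in higher dimensions, and we do not settle the general problem there.

## 2. Preliminaries

Let $(Y,\omega)$ be a compact connected Kähler manifold of dimension $n\ge2$, and put $V=\int_Y\omega^n$. We set $dd^c=\frac{i}{2\pi}\partial\bar\partial$, so that $\mathrm{Ric}(\omega)$ represents $c_1(Y)$ and the Fubini-Study form $\omega_{FS}$ represents the hyperplane class. The function
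$$S(\omega)=n\,\mathrm{Ric}(\omega)\wedge\omega^{n-1}/\omega^n$$
is a fixed positive multiple of the Riemannian scalar curvature. Its average is denoted by $\bar S$.

We write $\beta_u=\beta+dd^cu$ for a closed $(1,1)$-form $\beta$, and
$$\mathcal H=\{\varphi\in C^\infty(Y):\ \omega_\varphi>0,\ \sup\varphi=0\}.$$
Products of currents with bounded potentials are taken in the sense of Bedford and Taylor. We refer to [10] for their standard properties.

**Definition 2.1.** For a bounded $\omega$-psh function $u$ and a smooth closed real $(1,1)$-form $\beta$, set
$$E(u)=\frac1{n+1}\sum_{j=0}^n\int_Yu\,\omega^j\wedge\omega_u^{n-j},\qquad P_\beta(u)=\sum_{j=0}^{n-1}\int_Y(-u)\,\beta\wedge\omega^j\wedge\omega_u^{n-1-j}.$$
For $\varphi\in\mathcal H$, set
$$\mathrm{Ent}(\varphi)=\int_Y\log\frac{\omega_\varphi^n}{\omega^n}\;\omega_\varphi^n\ \ge0,\qquad e(\varphi)=\int_Y(-\varphi)\,\omega_\varphi^n\ \ge 0.$$

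**Convention 2.2.** The letter $C$ denotes constants which may depend on $\omega$ and on all auxiliary parameters, but not on the potentials under consideration.

Integration by parts gives
$$P_\beta(u)-P_\beta(v)=\sum_{j=0}^{n-1}\int_Y(v-u)\,\beta\wedge\omega_u^j\wedge\omega_v^{n-1-j},\tag{2.1}$$
$$P_{dd^cg}(u)=\int_Yg\,(\omega^n-\omega_u^n),\tag{2.2}$$
$$E(v)-E(u)\le\int_Y(v-u)\,\omega_u^n.\tag{2.3}$$
By (2.2), the functional $P_\beta$ depends only on the class of $\beta$, up to a bounded error. If $\beta\ge0$, then $P_\beta\ge0$ on $\mathcal H$. Jensen's inequality gives, for $\varphi\in\mathcal H$ and any bounded Borel function $v$,
$$\int_Yv\,\omega_\varphi^n\le\mathrm{Ent}(\varphi)+V\log\Big(\frac1V\int_Ye^v\omega^n\Big).\tag{2.4}$$

**Lemma 2.3.** *Let $\Theta$ be a Kähler form. There is an $\alpha>0$, depending only on $\Theta$, such that for every Kähler form $\omega\le3\Theta$ and all $\varphi,\psi\in\mathcal H$,*
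$$\int_Ye^{-\alpha\psi}\omega^n\le C,\qquad\int_Y(-\psi)\,\omega_\varphi^n\le\alpha^{-1}\mathrm{Ent}(\varphi)+C.$$

*Proof.* The function $\psi$ is $3\Theta$-psh, so the first inequality is Tian's [21]. The second follows from (2.4). $\square$

The next lemma is a standard energy estimate of Guedj and Zeriahi, cf. [10]. We prove it in order to display the constants.

**Lemma 2.4.** *Let $u,v\le0$ be bounded $\omega$-psh functions and let $0<\tau\le1$. Let either $k=n$ and $T=1$, or $k=n-1$ and $T$ be a smooth closed semipositive $(1,1)$-form. Then*
$$\int_Y(-u)\,\omega_v^k\wedge T\le2\tau\int_Y(-v)\,\omega_v^k\wedge T+2\tau^{-k}\int_Y(-u)\,\omega_u^k\wedge T.$$

*Proof.* For $s>0$ we have
$$\{u<-2s\}\subset\{v<-s/\tau\}\cup\{u<\tau v-s\}.$$
Since $\omega_{\tau v}\ge\tau\omega_v$, the comparison principle gives
$$\tau^k\int_{\{u<\tau v-s\}}\omega_v^k\wedge T\le\int_{\{u<\tau v-s\}}\omega_u^k\wedge T\le\int_{\{u<-s\}}\omega_u^k\wedge T.$$
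Now integrate in $s$. $\square$

**Lemma 2.5.** *Let $\varphi\in\mathcal H$, $t\ge0$ and $\varphi^t=\max(\varphi,-t)$. Then*
$$P_\omega(\varphi)-P_\omega(\varphi^t)\le n\int_Y(-\varphi-t)_+\,\omega_\varphi^n.$$
*In particular, $P_\omega(\varphi)\le n\,e(\varphi)$.*

*Proof.* We have $P_\omega(u)=-(n+1)E(u)+\int_Yu\,\omega_u^n$. The measures $\omega_{\varphi^t}^n$ and $\omega_\varphi^n$ agree on $\{\varphi>-t\}$ and have the same total mass, and $\varphi^t$ is constant off this set. Hence $\int\varphi^t\omega_{\varphi^t}^n=\int\varphi^t\omega_\varphi^n$. It follows that
$$P_\omega(\varphi)-P_\omega(\varphi^t)=(n+1)\big(E(\varphi^t)-E(\varphi)\big)-\int_Y(\varphi^t-\varphi)\,\omega_\varphi^n.$$
The claim follows from (2.3). The last assertion is the case $t=0$. $\square$

## 3. The scalar curvature equation with a source

Put $N=\mathrm{Ent}+P_{\mathrm{Ric}(\omega)}$. By Chen's formula [6], the K-energy is $\mathcal M=N+\bar SE$.

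**Assumption 3.1.** We have $\bar S>0$, and there is a $\delta>0$ such that $N\ge\delta\,\mathrm{Ent}-C$ on $\mathcal H$.

Choose $c\geq 0$ with $S(\omega)+c>0$. For $s\in[0,1]$ put
$$c_s=(1-s)c,\qquad\rho_s=(1-s)(S(\omega)+c)+s\bar S.$$
The functions $\rho_s$ lie between two positive constants. We consider the equation
$$(S(\omega_\varphi)+c_s)\,\omega_\varphi^n=\rho_s\,\omega^n,\qquad\varphi\in\mathcal H.\tag{3.1}$$
Both sides have total mass $(\bar S+c_s)V$. For $s=0$ it is solved by $\varphi=0$.

**Lemma 3.2.** *The set of $s$ for which (3.1) is solvable is open in $[0,1]$.*

*Proof.* Let $\varphi$ be a solution, and let $Lu\cdot\omega_\varphi^n$ be the derivative of the left side of (3.1) in the direction $u$. The operator $L$ is elliptic of order four and index zero. Write $\mathcal Du=\bar\partial\nabla^{1,0}u$. The variation formula for the scalar curvature [20, Chapter 4] and an integration by parts give
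$$-\int_Yu\,Lu\;\omega_\varphi^n=\int_Y\Big(|\mathcal Du|^2+(S(\omega_\varphi)+c_s)\,|\partial u|^2\Big)\omega_\varphi^n,$$
with suitably normalized norms. Since $S(\omega_\varphi)+c_s>0$, the kernel of $L$ consists of the constants. Therefore its image consists of all functions of mean zero. The implicit function theorem in Hölder spaces and elliptic regularity finish the proof. $\square$

**Lemma 3.3.** *Solutions of (3.1) satisfy $\mathrm{Ent}(\varphi)\le C$, uniformly in $s$.*

*Proof.* Let $u_\tau$ be the weak geodesic with $u_0=\varphi$ and $u_1=0$. It is convex in $\tau$, so $\dot u_0\le-\varphi$. By the convexity theorem and the slope inequality of Berman and Berndtsson [1],
$$\mathcal M(0)-\mathcal M(\varphi)\ge-\int_Y\dot u_0\,(S(\omega_\varphi)-\bar S)\,\omega_\varphi^n.$$
Moreover $E$ is affine along the geodesic, so $E(0)-E(\varphi)=\int_Y\dot u_0\,\omega_\varphi^n$. Since $N-c_sE=\mathcal M-(\bar S+c_s)E$, we obtain
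$$N(\varphi)-c_sE(\varphi)\le\int_Y\dot u_0\,\rho_s\,\omega^n\le\int_Y(-\varphi)\,\rho_s\,\omega^n\le C.$$
As $E(\varphi)\le0$, we get $N(\varphi)\le C$. Now use Assumption 3.1. $\square$

We shall use the following theorem of Chen and Cheng [7]: *a family of potentials in $\mathcal H$ with uniformly bounded entropy and uniformly bounded scalar curvature is bounded in $W^{4,p}$ for every $p<\infty$.*

**Theorem 3.4.** *Under Assumption 3.1, the class $[\omega]$ contains a Kähler metric of positive scalar curvature.*

*Proof.* Let $\varphi$ solve (3.1) and put $F=\log(\omega_\varphi^n/\omega^n)$. The equation reads
$$\Delta_\varphi F=\mathrm{tr}_\varphi\mathrm{Ric}(\omega)+c_s-\rho_se^{-F}.\tag{3.2}$$
By Lemma 3.3 and Lemma A.1 in the appendix, $|F|\le C$. Hence $S(\omega_\varphi)=\rho_se^{-F}-c_s$ is bounded, and $\varphi$ is bounded in $W^{4,p}$ for all $p$.

The metrics $\omega_\varphi$ are then uniformly equivalent to $\omega$ and bounded in $C^{1,1/2}$. Schauder estimates, applied alternately to (3.2) and to $\omega_\varphi^n=e^F\omega^n$, bound all derivatives of $\varphi$. So the set in Lemma 3.2 is also closed. At $s=1$ we obtain $S(\omega_\varphi)=\bar Se^{-F}>0$. $\square$

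## 4. Levels of small mass and exceptional divisors

In this section $\omega\le3\Theta$, and $\alpha$ is the constant of Lemma 2.3.

**Definition 4.1.** For $0<\kappa<1/3$ and $\varphi\in\mathcal H$, the *$\kappa$-level* of $\varphi$ is the largest $t\ge0$ such that
$$\int_{\{\varphi\le-t\}}\omega_\varphi^n\ge\kappa V.$$

The $\kappa$-level $t$ clearly satisfies
$$\kappa\,tV\le e(\varphi)\le\alpha^{-1}\mathrm{Ent}(\varphi)+C.\tag{4.1}$$

**Lemma 4.2.** *If $t$ is the $\kappa$-level of $\varphi$, then*
$$\int_Y(-\varphi-t)_+\,\omega_\varphi^n\le(3\kappa)^{1/n}\alpha^{-1}\mathrm{Ent}(\varphi)+C.$$

*Proof.* Let $s>t$. The compact set $\{\varphi\le-s\}$ has $\omega_\varphi^n$-mass less than $\kappa V$. So there is a smooth function $f>0$ such that $f\ge1/(2\kappa)$ on this set and $\int_Yf\,\omega_\varphi^n=V$. By Yau's theorem [23] there is a $\psi\in\mathcal H$ with $\omega_\psi^n=f\omega_\varphi^n$.

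Put $\lambda=(3\kappa)^{1/n}<1$. At a minimum point of $\varphi-\lambda\psi$ we have $\omega_\varphi\ge\lambda\omega_\psi$, and hence $3\kappa f\le1$. Therefore $\varphi>-s$ at this point. Since $\psi\le0$, it follows that $\varphi-\lambda\psi>-s$ everywhere. Thus $(-\varphi-s)_+\le\lambda(-\psi)$. Apply Lemma 2.3 and let $s$ decrease to $t$. $\square$

**Proposition 4.3.** *Let $D$ be an effective $\mathbb Q$-divisor on $Y$. Let $\beta$ be a smooth form in its class with $\beta\le\Lambda\omega$, where $\Lambda>0$. Then for every $0<\kappa<1/3$ and all $\varphi\in\mathcal H$,*
$$P_\beta(\varphi)\le\frac n\alpha\left(\Lambda(3\kappa)^{1/n}+\frac{D\cdot[\omega]^{n-1}}{\kappa V}\right)\mathrm{Ent}(\varphi)+C.$$

*Proof.* Let $t$ be the $\kappa$-level of $\varphi$. By (2.1), Lemma 2.5 and Lemma 4.2,
$$P_\beta(\varphi)-P_\beta(\varphi^t)\le\Lambda\big(P_\omega(\varphi)-P_\omega(\varphi^t)\big)\le\frac n\alpha\Lambda(3\kappa)^{1/n}\,\mathrm{Ent}(\varphi)+C.\tag{4.2}$$

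Write the current of integration as $[D]=\beta+dd^cg$, with $g\le0$ integrable. For a smooth $\omega$-psh function $u\ge-t$, formula (2.2) gives
$$P_\beta(u)=\sum_{j=0}^{n-1}\int_D(-u)\,\omega^j\wedge\omega_u^{n-1-j}+\int_Yg\,(\omega_u^n-\omega^n)\le n\,t\,D\cdot[\omega]^{n-1}+\int_Y(-g)\,\omega^n.$$
The function $\varphi^t$ is a uniform limit of such functions, namely of regularized maxima. So the same bound holds for $P_\beta(\varphi^t)$. We estimate $t$ by (4.1) and add (4.2). $\square$

## 5. Small fibers

Let $Y$ be projective. Let $p:Y\to\mathbb P^m$ be a surjective morphism with $1\le m<n$, and put $r=n-m$. Let $\iota:Y\to\mathbb P^l$ be another morphism. We set
$$\eta=p^*\omega_{FS},\qquad\theta=\iota^*\omega_{FS},\qquad d=\int_Y\eta^m\wedge\theta^r,$$
and assume that $d>0$. Fix a Kähler form $\Theta$ with $\Theta\ge\eta$ and $\Theta\ge\theta$. Let $U\subset\mathbb P^m$ be the Zariski open set of regular values of $p$, and write $Y_z=p^{-1}(z)$.

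**Definition 5.1.** Let $0<\epsilon\le1$. A Kähler form $\omega$ is *$\epsilon$-admissible* if
$$\eta+\epsilon\theta\le\omega\le\eta+\epsilon\theta+\epsilon^2\Theta.$$

Such a form satisfies $\omega\le\eta+2\epsilon\Theta\le3\Theta$. In this section $C_0$ denotes constants which depend only on $p$, $\iota$ and $\Theta$. Since $\eta^{m+1}=0$, we have
$$0\le V-\tbinom nm\,d\,\epsilon^r\le C_0\,\epsilon^{r+1}\le C_0\,\epsilon V.\tag{5.1}$$

**Lemma 5.2.** *There are constants $a\ge1$ and $\gamma>0$, and an $a\omega_{FS}$-psh function $G\le0$ on $\mathbb P^m$, depending only on $p$, $\iota$ and $\Theta$, with the following property. If $\omega$ is $\epsilon$-admissible and $\varphi\in\mathcal H$, then there is an $a\omega_{FS}$-psh function $\psi\le0$ on $\mathbb P^m$ such that*
$$\psi(z)=\int_{Y_z}\varphi\,\theta^r+\epsilon G(z)\quad\text{for }z\in U,\tag{5.2}$$
$$\int_Y(\psi\circ p-\varphi)_+\,\omega_\varphi^n\le\frac\epsilon\gamma\,\mathrm{Ent}(\varphi)+C.\tag{5.3}$$

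*Proof.* Let $B$ be the product of $r$ copies of the dual projective space of $\mathbb P^l$. Give it the product Fubini-Study form $\omega_B$ and the invariant probability measure $dB$. The incidence variety
$$I=\{(y,H_1,\dots,H_r)\in Y\times B:\ \iota(y)\in H_1\cap\dots\cap H_r\}$$
is a bundle over $Y$ with fiber $(\mathbb P^{l-1})^r$. The natural map $\Pi:I\to\mathbb P^m\times B$ is generically finite of degree $d$. We regard functions and forms on $Y$ as living on $I$.

The current $2\Pi_*\Theta$ is closed and positive. Write it as $\xi+dd^c\tilde G$, where $\xi$ is smooth and $\tilde G\le0$ is $\xi$-psh. Choose $b>0$ with $\xi\le b(\omega_{FS}+\omega_B)$. The function $\Pi_*\varphi$ is the sum of $\varphi$ over the sheets. Since $dd^c\varphi\ge-\eta-2\epsilon\Theta$, the function
$$w=\Pi_*\varphi+\epsilon\tilde G$$
satisfies
$$dd^cw\ge-(d+b)\,\omega_{FS}-b\epsilon\,\omega_B.$$
We replace $w$ by its quasi-psh representative. Note that $w\le0$. Also $w\circ\Pi\le\varphi$ almost everywhere on $I$, because all the other summands are nonpositive.

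Put $a=d+b$ and
$$\psi(z)=\int_Bw(z,\cdot)\,dB,\qquad G(z)=\int_B\tilde G(z,\cdot)\,dB.$$
These functions are $a\omega_{FS}$-psh. The average of the currents of hyperplanes is $\omega_{FS}$ (Crofton's formula), so (5.2) holds almost everywhere. The fiber integral is continuous on $U$, and a quasi-psh function is the limit of its averages over small balls. Hence (5.2) holds on all of $U$.

If $\psi(z)>-\infty$, then $w(z,\cdot)/\epsilon$ is $b\omega_B$-psh, and its supremum is at least $\psi(z)/\epsilon$. Tian's inequality on $B$ gives a $\gamma_1>0$ with
$$\int_Be^{\gamma_1(\psi(z)-w(z,\cdot))/\epsilon}\,dB\le C_0.$$
We integrate over $z$ and pull back by $\Pi$. This yields
$$\int_Ie^{\gamma_1(\psi\circ p-\varphi)/\epsilon}\,J\,dV_I\le C_0,$$
where $dV_I$ is a fixed smooth volume form and $J$ is the real Jacobian of $\Pi$. Locally $J$ is comparable to the squared modulus of a nonzero holomorphic function. So $J^{-1/(\ell-1)}$ is integrable for some $\ell>1$. Put $\gamma=\gamma_1/\ell$. Hölder's inequality and integration along the fibers of $I\to Y$ give
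$$\int_Ye^{\gamma(\psi\circ p-\varphi)/\epsilon}\,\Theta^n\le C_0.$$
Now (5.3) follows from (2.4), applied to $v=\gamma(\psi\circ p-\varphi)_+/\epsilon$. $\square$

**Proposition 5.3.** *For every $\delta>0$ there is an $\epsilon_*>0$ with the following property. If $\epsilon<\epsilon_*$ and $\omega$ is $\epsilon$-admissible, then*
$$e(\varphi)\le\delta\big(\mathrm{Ent}(\varphi)+P_\theta(\varphi)\big)+C\qquad\text{for all }\varphi\in\mathcal H.$$

*Proof.* Let $\kappa\in(0,1/3)$ and $\sigma\in(0,1]$ be parameters to be chosen. Let $t$ be the $\kappa$-level of $\varphi$, and take $\psi$ from Lemma 5.2. Put
$$h=a^{-1}\max(\psi,-t).$$
This function is $\omega_{FS}$-psh, and $-t\le h\le0$. We also write $h$ for its pullback to $Y$, which is $\eta$-psh and hence $\omega$-psh.

*Step 1. Reduction to the energy of $h$.* We have pointwise
$$-\varphi\le a(-h)+(\psi\circ p-\varphi)_++(-\varphi-t)_+.$$
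By (5.3) and Lemma 4.2,
$$e(\varphi)\le a\int_Y(-h)\,\omega_\varphi^n+C_0(\epsilon+\kappa^{1/n})\,\mathrm{Ent}(\varphi)+C.$$
Apply Lemma 2.4 with $u=h$, $v=\varphi$, $k=n$ and $\tau=1/(4a)$. After absorbing $\frac12e(\varphi)$, we get
$$e(\varphi)\le C_0\int_Y(-h)\,\omega_h^n+C_0(\epsilon+\kappa^{1/n})\,\mathrm{Ent}(\varphi)+C.\tag{5.4}$$

*Step 2. Passing to the base.* Since $\omega_h\ge\eta_h+\epsilon\theta$, the measure
$$\omega_h^n-\tbinom nm\,\epsilon^r\,\eta_h^m\wedge\theta^r$$
is positive. By (5.1) its mass is at most $C_0\epsilon V$.

Let $\nu=(\omega_{FS}+dd^ch)^m$ on $\mathbb P^m$. As $h$ is bounded, neither $\nu$ nor $\eta_h^m\wedge\theta^r$ charges proper analytic subsets. So integrals against the latter measure can be computed by fiber integration over $U$. Using $-h\le-\psi$, we find
$$\int_Y(-h)\,\omega_h^n\le C_0\,\epsilon^r\int_{\mathbb P^m}(-\psi)\,d\nu+C_0\,\epsilon\,tV.$$
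By (5.2),
$$\int_{\mathbb P^m}(-\psi)\,d\nu=\int_Y(-\varphi)\,\eta_h^m\wedge\theta^r+\epsilon\int_{\mathbb P^m}(-G)\,d\nu.$$
The Chern-Levine-Nirenberg inequality [10] gives
$$\int_{\mathbb P^m}(-G)\,d\nu\le\int_{\mathbb P^m}(-G)\,\omega_{FS}^m+m\,a\,t.$$
Altogether,
$$\int_Y(-h)\,\omega_h^n\le C_0\,\epsilon^r\int_Y(-\varphi)\,\eta_h^m\wedge\theta^r+C_0\,\epsilon\,tV+C.\tag{5.5}$$

*Step 3. The gain from the fibers.* We have $\omega_h^{n-1}\ge\epsilon^{r-1}\eta_h^m\wedge\theta^{r-1}$. Apply Lemma 2.4 with $u=\varphi$, $v=h$, $T=\theta$ and $\tau=\sigma$. Since $\epsilon\theta\le\omega$, we obtain
$$\begin{aligned}\epsilon^r\int_Y(-\varphi)\,\eta_h^m\wedge\theta^r&\le\epsilon\int_Y(-\varphi)\,\omega_h^{n-1}\wedge\theta\\&\le2\sigma\,tV+2\epsilon\,\sigma^{1-n}P_\theta(\varphi).\end{aligned}\tag{5.6}$$

*Step 4. Choice of the parameters.* We combine (5.4), (5.5) and (5.6) with the bound $tV\le e(\varphi)/\kappa$ from (4.1). The result is
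$$e(\varphi)\le C_0\,\frac{\sigma+\epsilon}{\kappa}\,e(\varphi)+C_0\,\epsilon\,\sigma^{1-n}P_\theta(\varphi)+C_0(\epsilon+\kappa^{1/n})\,\mathrm{Ent}(\varphi)+C.$$
First choose $\kappa$ with $C_0\kappa^{1/n}\le\delta/4$. Then choose $\sigma$ with $C_0\sigma/\kappa\le1/4$. For all sufficiently small $\epsilon$, the first coefficient is at most $1/2$ and the other two are at most $\delta/2$. $\square$

## 6. Fano towers and uniruled threefolds

**Definition 6.1.** A *Fano tower* on a projective manifold $Y$ of dimension $n$ is a chain of surjective morphisms of projective varieties
$$Y=X_k\xrightarrow{\ \pi_k\ }X_{k-1}\longrightarrow\cdots\xrightarrow{\ \pi_1\ }X_0\xrightarrow{\ f\ }Z,\qquad k\ge0,$$
with the following properties:

1. each $X_i$ is normal, and $K_{X_i}$ is $\mathbb Q$-Cartier;
2. each $\pi_i$ is birational, and $-K_{X_i}$ is $\pi_i$-ample;
3. $\dim Z<n$, and $-K_{X_0}$ is $f$-ample.

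**Theorem 6.2.** *A projective manifold with a Fano tower carries a Hodge metric of positive scalar curvature.*

*Proof.* We omit pullbacks to $Y$ from the notation. Put $m=\dim Z$ and $r=n-m$.

*Step 1. The forms.* If $m\ge1$, choose a very ample divisor $L$ on $Z$ such that $f^*L-K_{X_0}$ is ample. A general linear projection is a finite map $Z\to\mathbb P^m$ which pulls the hyperplane class back to $L$. Let $p:Y\to\mathbb P^m$ be the composition, and put $\eta=p^*\omega_{FS}$. If $m=0$, put $L=0$ and $\eta=0$.

Choose $q\ge1$ such that $A_0=q(f^*L-K_{X_0})$ is very ample. Let $\iota:Y\to X_0\subset\mathbb P^l$ be the resulting morphism, and put $\theta_0=\iota^*\omega_{FS}$. Then $d=\int_Y\eta^m\wedge\theta_0^r>0$.

For $i\ge1$ put $D_i=K_{X_i}-\pi_i^*K_{X_{i-1}}$. This divisor is $\pi_i$-exceptional, and $-D_i$ is $\pi_i$-ample. By the negativity lemma [15, Lemma 3.39], $D_i$ is effective. Choose integers $m_i>0$ inductively so that
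$$A_i=m_i\pi_i^*A_{i-1}-D_i$$
is ample on $X_i$. Let $\theta_i$ be the semipositive form on $Y$ in the class $A_i$ given by a projective embedding of $X_i$. The form $\theta_k$ is Kähler, and so is
$$\Theta=\eta+\theta_0+\dots+\theta_k.$$
The form $\beta_i=m_i\theta_{i-1}-\theta_i$ represents $D_i$, and
$$c_1(Y)=\Big[q^{-1}\theta_0-\eta-\sum_{i=1}^k\beta_i\Big].\tag{6.1}$$

We shall take
$$\omega=\eta+\epsilon_0\theta_0+\epsilon_1\theta_1+\dots+\epsilon_k\theta_k,$$
with positive rational coefficients such that $\epsilon_0\le1$ and $\epsilon_i\le\epsilon_0^2$ for $i\ge1$. Such a form is $\epsilon_0$-admissible for $\theta=\theta_0$. In particular, the constant $\alpha$ of Lemma 2.3 does not depend on the coefficients.

*Step 2. The choice of $\epsilon_0$.* Suppose that $m\geq 1$. By Lemma 2.5 we have $P_\eta\le P_\omega\le n\,e$. Apply Proposition 5.3 with $n\delta=\min(1/4,1/q)$. For small $\epsilon_0$, and for all choices of the other coefficients, we get
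$$P_\eta\le\tfrac14\mathrm{Ent}+q^{-1}P_{\theta_0}+C.\tag{6.2}$$
Moreover $\int\theta_0\wedge\omega^{n-1}\ge d\,\epsilon_0^{r-1}$, while $\int\eta\wedge\omega^{n-1}\le V\le C_0\epsilon_0^r$. So we may also require
$$\int_Y(q^{-1}\theta_0-\eta)\wedge\omega^{n-1}\ge\frac{d\,\epsilon_0^{r-1}}{2q}.\tag{6.3}$$
For $m=0$ both inequalities are trivial. We now fix $\epsilon_0$. Note that
$$V\ge V_0:=\int_Y(\eta+\epsilon_0\theta_0)^n>0.$$

*Step 3. The choice of the other coefficients.* Suppose that $\epsilon_0,\dots,\epsilon_{i-1}$ have been fixed. Put $\Lambda_i=m_i/\epsilon_{i-1}$, so that $\beta_i\le\Lambda_i\omega$. Choose $\kappa_i\in(0,1/3)$ with
$$\frac n\alpha\,\Lambda_i(3\kappa_i)^{1/n}\le\frac1{8k}.$$
The class of $\eta+\sum_{j<i}\epsilon_j\theta_j$ is pulled back from $X_{i-1}$, and the pushforward of $D_i$ to $X_{i-1}$ is zero. By the projection formula, $D_i\cdot[\omega]^{n-1}$ tends to zero with $(\epsilon_i,\dots,\epsilon_k)$. Hence there is a $b_i>0$ such that
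$$\frac n\alpha\cdot\frac{D_i\cdot[\omega]^{n-1}}{\kappa_iV_0}\le\frac1{8k},\qquad D_i\cdot[\omega]^{n-1}\le\frac{d\,\epsilon_0^{r-1}}{4qk}\tag{6.4}$$
whenever $\epsilon_i,\dots,\epsilon_k\le b_i$. We choose a positive rational $\epsilon_i\le\min(\epsilon_0^2,b_1,\dots,b_i)$ and continue.

For the final form $\omega$, Proposition 4.3 gives
$$P_{\beta_i}\le\frac1{4k}\mathrm{Ent}+C,\qquad i=1,\dots,k.\tag{6.5}$$

*Step 4. Conclusion.* By (6.1), (6.3) and (6.4), we have $\bar S>0$. By (6.1), (2.2), (6.2) and (6.5),
$$N\ge\mathrm{Ent}+q^{-1}P_{\theta_0}-P_\eta-\sum_{i=1}^kP_{\beta_i}-C\ge\tfrac12\mathrm{Ent}-C.$$
So Assumption 3.1 holds, and Theorem 3.4 gives a metric of positive scalar curvature in the rational class $[\omega]$. A multiple of it is a Hodge metric. $\square$

The blow-up of a manifold along a smooth center of codimension at least two has relatively ample anticanonical divisor. So it extends a given Fano tower. By Hironaka's theorem [13], any birational map from a projective manifold to a projective variety becomes a morphism after finitely many such blow-ups.

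**Corollary 6.3.** *(1) Let $Y\to Z$ be a surjective morphism from a projective manifold to a projective variety of smaller dimension, with $-K_Y$ relatively ample. Then $Y$ carries a Hodge metric of positive scalar curvature, and so does every iterated blow-up of $Y$ along smooth centers.*

*(2) Let $X$ be a projective manifold with a dominant rational map whose general fiber is a rational curve. Then there is a birational morphism $Y\to X$ from a projective manifold with a Hodge metric of positive scalar curvature.*

*Proof.* Part (1) follows from Theorem 6.2 and the preceding remark. In (2), Sarkisov's theorem [19] shows that $X$ is birational to a standard conic bundle. This is a smooth projective variety with relatively ample anticanonical divisor. Now apply (1) and Hironaka's theorem. $\square$

For threefolds we need two results from birational geometry.

**(Mori [18]; see also [15].)** *A uniruled smooth projective threefold is birational to a projective threefold $X_0$ with terminal singularities, which has a surjective morphism $f:X_0\to Z$ with $\dim Z<3$ and $-K_{X_0}$ $f$-ample.*

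**(J. A. Chen [5].)** *Every three-dimensional terminal singularity can be resolved by a finite sequence of morphisms, each of which is a divisorial contraction to a point. In particular, all the intermediate spaces are terminal, and each morphism has relatively ample anticanonical divisor.*

**Theorem 6.4.** *For a smooth projective threefold $X$ the following are equivalent.*

1. *$X$ is uniruled.*
2. *There is a birational morphism $Y\to X$, where $Y$ is a projective manifold with a Hodge metric of positive scalar curvature.*
3. *$X$ is birational to a projective manifold with a Kähler metric of positive scalar curvature.*

*Proof.* Assume (1), and take $f:X_0\to Z$ from Mori's theorem. Terminal threefold singularities are isolated. We resolve them one after another by Chen's theorem. Each step is the blow-up of an ideal supported at a single point, so it defines a projective modification of the whole variety. We obtain a Fano tower on a projective manifold birational to $X$. After further blow-ups along smooth centers, we have a Fano tower on a manifold $Y$ with a birational morphism to $X$. Theorem 6.2 gives (2).

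Clearly (2) implies (3). Finally, let $Y$ be a projective threefold birational to $X$ with a Kähler metric $\omega$ of positive scalar curvature. Then $K_Y\cdot[\omega]^2<0$, so $K_Y$ is not pseudoeffective. As in [12], the theorem of [3] shows that $Y$ is uniruled. Hence so is $X$. $\square$

**Remark 6.5.** In every dimension, a uniruled projective manifold is birational to a Mori fiber space with terminal singularities [2]. Therefore Theorem 6.4 holds in any dimension in which projective terminal varieties can be resolved by chains of morphisms satisfying (1) and (2) of Definition 6.1. No further analysis would be needed.

## Appendix A. A uniform estimate

The right side of (3.2) is not bounded a priori, so we have to bound $F$ before quoting [7]. The auxiliary potential and the first test function below are those of Chen and Cheng. We use Kołodziej's estimate [16]: if $u\in\mathcal H$ and $\omega_u^n/\omega^n$ is bounded in $L^2$, then $u$ is uniformly bounded.

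**Lemma A.1.** *Let $\varphi\in\mathcal H$ solve (3.2), and assume that $\mathrm{Ent}(\varphi)\le C$. Then $|F|\le C$, uniformly in $s$.*

*Proof.* Choose $A>0$ with $-A\omega\le\mathrm{Ric}(\omega)\le A\omega$, and put $\Lambda=A+2$. Take $\alpha$ from Lemma 2.3 with $\Theta=\omega$, and put $\gamma=\min(1,\alpha/3)$. Let $\psi\in\mathcal H$ solve
$$\omega_\psi^n=b^{-1}\sqrt{1+F^2}\;\omega_\varphi^n,\qquad b=\frac1V\int_Y\sqrt{1+F^2}\;\omega_\varphi^n.$$
The entropy bound gives $1\le b\le C$. Put $v=\gamma\psi-\Lambda\varphi$ and $M=\max v$.

By (3.2) and the inequality of arithmetic and geometric means,
$$\Delta_\varphi(F+v)\ge\gamma n\,b^{-1/n}(1+F^2)^{1/2n}-\Lambda n-\rho_se^{-F}.$$
So $F\le C$ at a maximum point of $F+v$. Consequently,
$$F\le C+M-v\quad\text{on }Y.\tag{A.1}$$

Next we bound $M$. Let $W=\{v>M-1\}$ and $|W|=\int_W\omega^n$. Choose a smooth function $f$ supported in $W$, with $0\le f\le|W|^{-1/2}$, and equal to $|W|^{-1/2}$ on $\{v\ge M-\frac12\}$. Let $w\in\mathcal H$ be such that $\omega_w^n$ is a constant multiple of $(1+f)\omega^n$. Since $\|f\|_{L^2}\le1$, we have
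$$\omega_w^n\ge C^{-1}f\,\omega^n,\qquad-C_1\le w\le0,$$
with a uniform constant $C_1\ge1$.

Put $\tau=1/(2C_1)$, and let $x$ be a maximum point of $v+\tau w$. Then $v(x)\ge M-\frac12$, so $F(x)\le C$ by (A.1). At $x$ we also have
$$\Lambda\omega_\varphi\ge\gamma\omega_\psi+\tau\omega_w+(\Lambda-\gamma-\tau)\omega\ge\tau\omega_w.$$
Taking determinants, we find $|W|^{-1/2}\le C$. On the other hand, $-\Lambda\varphi\ge v>M-1$ on $W$. Hence
$$(M-1)|W|\le\Lambda\int_Y(-\varphi)\,\omega^n\le C,$$
and therefore $M\le C$.

Now (A.1) gives $F\le C-\gamma\psi$. Since $3\gamma\le\alpha$, both $e^F$ and $\sqrt{1+F^2}\,e^F$ are bounded in $L^2$. By Kołodziej's estimate, $\varphi$ and $\psi$ are uniformly bounded. Thus $F\le C$.

Finally, (3.2) gives
$$\Delta_\varphi(F+\Lambda\varphi)\le c+\Lambda n-\mathrm{tr}_\varphi\omega\le c+\Lambda n-ne^{-F/n}.$$
So $F\ge-C$ at a minimum point of $F+\Lambda\varphi$. Since $\varphi$ is bounded, $F\ge-C$ everywhere. $\square$
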